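\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\A{\mathcal{A}}
\def\eps{\varepsilon}
\def\lmax{\lambda_{\max}}
\def\lmin{\lambda_{\min}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Spectral edges of incoherent random sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extreme eigenvalues of $\sum_j\xi_jf_jf_j^*$, where the $\xi_j$ are i.i.d. Bernoulli variables and the $f_j$ form a deterministic tight frame with small inner products. They converge to the edges of the MANOVA law, as predicted by Haikin, Zamir and Gavish. We also obtain the limit in Tropp's quartercircle conjecture on random submatrices of the Fourier matrix. More generally, matrices with i.i.d. eigenvalues and mutually incoherent eigenbases are strongly asymptotically free, with a large deviation bound whose speed has the optimal exponent. The Bai--Yin law follows for every isotropic distribution on the sphere whose samples are nearly orthogonal. The proofs iterate a resolvent update along a random ordering of the vectors.
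\end{abstract}
\maketitle

\section{Introduction}

Let $f_1,\ldots,f_n\in\C^D$ be unit vectors forming a tight frame, so that $\sum_jf_jf_j^*=(n/D)I$, and let $\xi_j$ be i.i.d. Bernoulli($\rho$) variables. Our subject is the matrix
\begin{equation}\label{eq:S}
S:=\sum_{j=1}^n\xi_jf_jf_j^*
\end{equation}
and the maximum and minimum of $\langle x,Sx\rangle$ over the unit sphere. These govern the conditioning of a frame after random erasures, the distortion of subsampled transforms, and discrete uncertainty principles. The vectors are deterministic. All we know is that their \emph{coherence} $\max_{j\ne k}|\langle f_j,f_k\rangle|$ is small. With $\alpha=\rho n/D$, put
\begin{equation}\label{eq:edges}
\lambda_\pm(\alpha,\rho):=\big(\sqrt{1-\rho}\pm\sqrt{\alpha-\rho}\,\big)^2 .
\end{equation}
These are the edges of Wachter's MANOVA law, which describes $S$ for a Haar distributed frame. Numerical experiments led to the following predictions.

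\begin{conjecture}\label{conj}
(a) \cite{Tr1}. For $\delta<1/2$, the norm of a random $\delta n\times\delta n$ submatrix of the unitary discrete Fourier transform (DFT) tends to $2\sqrt{\delta(1-\delta)}$.

(b) \cite{HZG}. For equiangular tight frames, and other structured tight frames of small coherence, with $D/n$ and $\rho$ converging in $(0,1)$, the extreme non-trivial eigenvalues of $S$ tend to $\lambda_\pm$.
\end{conjecture}

Here the trivial eigenvalues are the copies of $0$ and $n/D$ forced by dimension counting.

The bulk of the spectrum is understood. It was found for the DFT in \cite{TCSV,Fa}, for Paley frames in \cite{MMP}, and for general incoherent frames in \cite{Ku}. Weak asymptotic freeness for Hadamard-type matrices is proved in \cite{AF}. At the edge, the estimates of \cite{BT,Ru,Tr1,Tr2} lose logarithms, constants or powers, and \cite{Ku} gives a sufficient condition which is verified there for Haar frames. The sharp matrix concentration inequalities of \cite{BBH,BH} require summands of small norm, while those in \eqref{eq:S} have norm one. The strong convergence theorems of \cite{HT,CM} concern Gaussian and Haar matrices. We prove both parts of Conjecture \ref{conj}, of which we know no earlier proof, as special cases of more general results.

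Our method bears a resemblance to the treatment by Dembo and Zeitouni \cite{DZ} of a quadratic form $W$ in a random external field $h$. They use a Lagrange multiplier $\theta$ to replace the supremum over the sphere by the resolvent form $\langle h,(\theta-W)^{-1}h\rangle$, and then study that form with $W$ frozen and only $h$ random. Similarly, for $\theta>W$, one has $W+hh^*<\theta$ exactly when this form is less than one. We apply this criterion once for each summand. The summands are added in random order, so that the next vector is a random field for the frozen sum of its predecessors.

Several ingredients are borrowed. Rank one updates of a resolvent barrier appear in \cite{BSS,SV,CT}, martingales from elimination in random order in \cite{KS}, and resolvent martingales in \cite{SW}. Our centering of the updates is the coherent potential approximation \cite{So}, whose relation to freeness is described in \cite{NS}. The new step is a closed system of three estimates, Proposition \ref{prop:mart}, which keeps all off-diagonal resolvent forms small up to the exact edge.

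We first state a finite $n$ bound, Theorem \ref{thm:main}. From it we derive strong freeness, Theorem \ref{thm:free}. The last part of the introduction gives the explicit edges for frames, including the sparse regime $\rho\to0$.

\subsection{A dual bound for sums of independent low rank matrices}
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $\tr$ for the unnormalized trace. Scalars stand for multiples of the identity. For Hermitian $t>-1$ let $V(t):=t(1+t)^{-1}$.

Fix an integer $r\ge1$ and a constant $K\ge1$. For $n\ge2$, let $F_1,\ldots,F_n:\C^r\to\C^D$ be deterministic isometries. Let $N$ be the block matrix with $N_{jk}=F_j^*F_k$ for $j\ne k$ and $N_{jj}=0$. Let $t_1,\ldots,t_n$ be independent Hermitian $r\times r$ random matrices.

\begin{assumption}\label{ass:main}
For some $\rho\in(0,1]$ and $\mu>0$:

(A1). $\rho\|\sum_jF_jF_j^*\|\le K$, and $\|N_{jk}\|\le\mu$ for all $j,k$.

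(A2). $\E t_j=0$, $\ K^{-1}-1\le t_j\le K$, and $\E\|t_j\|^2\le K\rho$.

(A3). There are deterministic matrices $0\le Z_j\le K$ such that, for every $a$,
\[
\sum_jN_{aj}\big(\E[t_jZ_jt_j]+\rho/K\big)N_{ja}\le Z_a-1/K .
\]
\end{assumption}

\begin{theorem}\label{thm:main}
Let $X=\sum_jF_jV(t_j)F_j^*$. For each $\eps>0$ there is $C=C(r,K,\eps)$ such that the following hold under Assumption \ref{ass:main}.

(a). If $\mu\le e^{-C\sqrt{\log n}}$, then $\E(\lmax(X)-1)_+\le\eps$.

(b). If $\rho=1$, then
$\P(\lmax(X)>1+\eps)\le2\exp\big(-\mu^{-1}e^{-C\sqrt{\log n}}\big)$.
\end{theorem}

In view of this bound, we call a positive sequence $\mu_n$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\log(1/\mu_n)\big/\sqrt{\log n}\to\infty .
\end{equation}
Every negative power of $n$ is admissible.

\subsection{Strong freeness in incoherent bases}
Let $H_1,\ldots,H_d$ be deterministic $n\times n$ unitary matrices, and denote their $dn$ columns by $h_a$. Set
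\[
Y_i=H_i\,\mathrm{diag}(\xi_{i1},\ldots,\xi_{in})\,H_i^*,
\]
where the $\xi_{ij}$ are independent and $\xi_{ij}$ has a fixed compactly supported law $\nu_i$ on $\C$. We also allow a tuple $\mathbf A_n$ of deterministic matrices, possibly empty. Its limit $\mathbf a$ generates a unital $C^*$-algebra $\A_0$ with a faithful tracial state $\tau$. We exclude the trivial case $d=1$, $\A_0=\C$.

\begin{assumption}\label{ass:free}
There is an admissible $\mu_n$ such that for every $*$-polynomial $q$, constants included:

(B1). $\|q(\mathbf A_n)\|\to\|q(\mathbf a)\|$.

(B2). $\max_a|\langle h_a,q(\mathbf A_n)h_a\rangle-\tau(q(\mathbf a))|\to0$.

(B3). $\max_{a\ne b}|\langle h_a,q(\mathbf A_n)h_b\rangle|=O(\mu_n)$.
\end{assumption}

For empty $\mathbf A_n$ this says only that the entries of $H_i^*H_k$, $i\ne k$, are $O(\mu_n)$. Let $\mathbf y=(y_1,\ldots,y_d)$ be normal elements with laws $\nu_i$, free from each other and from $\mathbf a$, in the reduced free product.

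\begin{theorem}\label{thm:free}
Let Assumption \ref{ass:free} hold. For every $*$-polynomial $q$ and $\eps>0$ there is $C$ such that, for all large $n$, with probability at least $1-C\exp(-\mu_n^{-1}e^{-C\sqrt{\log n}})$,
\[
\big|\,\|q(\mathbf A_n,\mathbf Y)\|-\|q(\mathbf a,\mathbf y)\|\,\big|\le\eps,
\qquad
\big|n^{-1}\tr q(\mathbf A_n,\mathbf Y)-\tau(q(\mathbf a,\mathbf y))\big|\le\eps .
\]
In particular, $(\mathbf A_n,\mathbf Y)$ converges strongly to $(\mathbf a,\mathbf y)$ almost surely.
\end{theorem}

\begin{corollary}\label{cor:dft}
Let $H$ be an $n\times n$ unitary matrix whose entries are bounded by an admissible $\mu_n$. Form $H'$ by keeping each row with probability $\delta_1$ and each column with probability $\delta_2$, independently, where $\delta_1,\delta_2>0$ and $\delta_1+\delta_2<1$.

(a). Almost surely, $\|H'\|\to\ell:=\sqrt{\delta_1(1-\delta_2)}+\sqrt{\delta_2(1-\delta_1)}$. The same limit holds in probability for uniformly chosen sets of $\lfloor\delta_1n\rfloor$ rows and $\lfloor\delta_2n\rfloor$ columns.

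(b). If $H$ is the DFT and $0<\eps<1-\ell$, then along perfect squares $n$,
\[
\P(\|H'\|>\ell+\eps)=\exp(-n^{1/2+o(1)}).
\]
\end{corollary}

\begin{remark}\label{rem:gap}
Part (a) gives Conjecture \ref{conj}(a). In \cite{Tr1} it is also conjectured that the limit bounds $\E\|H'\|$ at finite $n$, which we do not prove. Some rate of decay of $\mu_n$ is necessary. Indeed, take a direct sum of DFTs of order $k^2$, with $k\sim c\log n$ and $c$ small. By the proof of (b), with high probability some block contributes a submatrix of norm one. We do not close the gap between $\mu_n\asymp1/\log n$ and \eqref{eq:adm}.
\end{remark}

\subsection{Explicit edges}
We return to \eqref{eq:S}, allowing approximate frames and $\rho=\rho_n\to0$.

\begin{assumption}\label{ass:frame}
As $n,D\to\infty$:

(C1). $\max_j|\,\|f_j\|-1|\to0$ and $\|(D/n)\sum_jf_jf_j^*-1\|\to0$.

(C2). The coherence is bounded by an admissible $\mu_n$.

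(C3). $\rho\to\rho_0\in[0,1)$ and $\rho n/D\to\alpha\in(\rho_0,\infty)$.
\end{assumption}

\begin{theorem}\label{thm:frame}
Let Assumption \ref{ass:frame} hold and write $\lambda_\pm=\lambda_\pm(\alpha,\rho_0)$. The following limits hold in probability, both for Bernoulli sampling and for a uniformly chosen subset of size $(1+o(1))\rho n$.

(a). If $\rho_0(1+1/\alpha)<1$, then $\lmax(S)\to\lambda_+$.

(b). If $\alpha>1$, then $\lmin(S)\to\lambda_-$.

(c). If $\alpha<1$, $\rho_0>0$, and the frame is exactly tight with unit vectors, then the smallest eigenvalue of the Gram matrix of the selected vectors tends to $\lambda_-$.
\end{theorem}

\begin{remark}
For an exactly tight frame with $\rho_0(1+1/\alpha)>1$, part (c) applied to the unselected vectors shows that the largest non-trivial eigenvalue tends to $\lambda_+$. So Conjecture \ref{conj}(b) holds away from the two boundary cases in which $\lambda_\pm$ meets a trivial eigenvalue. The Paley frame has $D/n=1/2$. Hence the $\pm1$ adjacency matrix of a random induced subgraph, of density $\rho<1/2$, of the Paley graph on $q$ vertices has extreme eigenvalues $\pm(2\sqrt{\rho(1-\rho)}+o(1))\sqrt q$.
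\end{remark}

The case $\rho_0=0$ gives the Bai--Yin limits $(1\pm\sqrt\alpha)^2$.

\begin{corollary}\label{cor:BY}
Let $k/D\to\alpha\in(0,\infty)$ as $D\to\infty$. All limits below are in probability.

(a). Let $x_1,\ldots,x_k$ be i.i.d. unit vectors in $\C^D$ with $\E x_1x_1^*=I/D$. Suppose that $D^3\,\P(|\langle x_1,x_2\rangle|>\mu_D)\to0$ for some admissible $\mu_D$. Then $\lmax(\sum_jx_jx_j^*)\to(1+\sqrt\alpha)^2$ and, if $\alpha>1$, $\lmin(\sum_jx_jx_j^*)\to(1-\sqrt\alpha)^2$.

(b). Part (a) applies to tensor products of $l$ independent uniform unit vectors in $\C^d$, for any $d\ge2$ and $l\ge1$ with $D=d^l\to\infty$.

(c). Let $H$ be an $n\times n$ unitary matrix with entries of modulus $n^{-1/2}$, and $U$ any $n\times D$ isometry. Let $E_1,E_2$ be diagonal matrices of independent uniform signs, and let $R$ select $k$ rows uniformly. If $\alpha>1$, $D=o(n)$ and $\log D/\sqrt{\log n}\to\infty$, then the extreme singular values of $\sqrt{n/k}\,RHE_2HE_1U$ tend to $1\pm\alpha^{-1/2}$.
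\end{corollary}

Part (a) should be compared with \cite{CT}, where tail bounds are assumed for all orthogonal projections of $x_1$. Here only one inner product is involved. For product vectors, the upper edge was found in \cite{AHH} when $d$ is large compared with $l$. Part (b) covers both edges and includes $d=2$.

We end with the heuristics behind Theorem \ref{thm:main}, for $r=\rho=1$ and $\E t_j^2=\sigma^2$. Three quantities evolve as the summands are added.
\begin{enumerate}
\item The resolvent form of the next vector stays close to one. The parametrization $V(t)$ then makes the resolvent update proportional to $t$, and so centered.
\item The off-diagonal forms are therefore martingales. Their variance is comparable to their own square, so they have log-normal tails. This is the source of the factor $e^{C\sqrt{\log n}}$.
\item The squared norm $y$ of a row of these forms follows $y'=\sigma^2y^2$. It stays finite up to time one exactly when $\sigma^2y(0)<1$. This is (A3), and equality locates the edge.
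\end{enumerate}

\section{Proofs}

\subsection{A finite dimensional duality}
Let $F=(F_1,\ldots,F_n)$, so that $F^*F=1+N$. For $I\subset\{1,\ldots,n\}$ let $e_I$ be the inclusion of the corresponding blocks in $\C^{rn}$, with $e_j=e_{\{j\}}$, and write $A_{II}=e_I^*Ae_I$. For a Hermitian block diagonal matrix $T>-1$ put $X(T)=FV(T)F^*$. Then
\begin{equation}\label{eq:dual}
1-F^*FV(T)=(1-NT)(1+T)^{-1}.
\end{equation}
Thus $1-X(T)$ is invertible if and only if $1-NT$ is. Call $T$ \emph{feasible} if $X(T)<1$, and in that case define the Hermitian matrix $N_T:=(1-NT)^{-1}N$. The matrix $T=0$ is feasible, and $N_0=N$.

\begin{lemma}\label{lem:dual}
Let $T$ be feasible and let $T'=T+e_IEe_I^*>-1$ be Hermitian and block diagonal. If $\|(N_T)_{II}\|\,\|E\|<1$, then $T'$ is feasible and
\[
N_{T'}=N_T+N_Te_IE\big(1-(N_T)_{II}E\big)^{-1}e_I^*N_T .
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $T_s=T+se_IEe_I^*$, which exceeds $-1$. We have
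\[
1-NT_s=(1-NT)(1-sN_Te_IEe_I^*),
\]
and the last factor has determinant $\det(1-s(N_T)_{II}E)\ne0$. So $1-X(T_s)$ is invertible for every $s$. It is positive at $s=0$, hence also at $s=1$. The formula follows by inverting the last factor at $s=1$.
\end{proof}

\subsection{An auxiliary martingale}
Let Assumption \ref{ass:main} hold. Fix an integer $L\ge1$ and set $m=Ln$. Let $J_1,\ldots,J_m$ be i.i.d. uniform indices, independent of the $t_j$. Let $U_k$ be the set of indices that are not among $J_1,\ldots,J_k$. Define $\tau_k=t_{J_k}\mathbf 1\{J_k\in U_{k-1}\}$ and
\begin{equation}\label{eq:mart}
N^{(0)}=N,\qquad N^{(k)}=N^{(k-1)}+N^{(k-1)}e_{J_k}\tau_ke_{J_k}^*N^{(k-1)} .
\end{equation}
We use the filtration generated by the pairs $(J_k,\tau_k)$. For a constant $c$, put
\[
p=2\lceil\sqrt{\log n}\rceil,\qquad\Lambda=e^{cp},\qquad\nu=\Lambda\mu .
\]
In this subsection and the next, $C_1,C_2,\ldots$ depend only on $r,K,L$, and $c$ is taken large in terms of these three parameters.

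\begin{proposition}\label{prop:mart}
If $c$ is large and $\mu\le\Lambda^{-3}$, then the event
\[
\mathcal E=\big\{\|N^{(k)}_{ab}\|\le\nu\ \text{ for all }a,b\text{ and all }k\le m\big\}
\]
has probability at least $1-3n^{-2c}$.
\end{proposition}

\begin{proof}
Put $\Sigma_j=\E[t_jZ_jt_j]$, so that $0\le\Sigma_j\le K^2\rho$. Let $B^{(k)}$ be block diagonal with blocks $\rho/K+\Sigma_j\mathbf 1\{j\in U_k\}$, and let $W^{(k)}=N^{(k)}B^{(k)}N^{(k)}$. Stop the process at the first time that one of the following fails:
\[
\text{(i) }\max_{a,b}\|N^{(k)}_{ab}\|\le\nu,\qquad
\text{(ii) }\rho\|N^{(k)}\|\le\Lambda,\qquad
\text{(iii) }W^{(k)}_{aa}\le Z_a\ \text{ for all }a.
\]
All three hold at time zero, where also $W^{(0)}_{aa}\le Z_a-1/K$ by (A3). We bound separately the probability that each one fails at the stopping time.

Consider a step taken before stopping. We drop superscripts and mark the new values by primes. Write $\E_j$ for expectation given the past and given that the new index is $j$. Then $\E_j\tau=0$, $\|\tau\|\le K$ and $\E_j\|\tau\|^2\le K\rho$. Since $B\ge\rho/K$, condition (iii) gives
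\begin{equation}\label{eq:row}
\rho\sum_b\|N_{ab}\|_2^2\le rK^2\qquad\text{for every }a .
\end{equation}
Note also that $\nu\le\Lambda^{-2}$, so that $Kp\nu\le1$.

\medskip\noindent
{\bf I.} \emph{The entries.} Let $\Phi=\sum_{a,b}\|N_{ab}\|_2^p$. The increment $y=N_{aj}\tau N_{jb}$ of $N_{ab}$ is centered and satisfies
\[
\|y\|_2\le\|N_{aj}\|_2/p,\qquad \E_j\|y\|_2^2\le K\rho\|N_{aj}\|_2^2\|N_{jb}\|_2^2 .
\]
The Hessian of $x\mapsto\|x\|_2^p$ has norm at most $p^2\|x\|_2^{p-2}$. Along the segment from $N_{ab}$ to $N_{ab}+y$, we have $\|x\|_2^{p-2}\le e\max(\|N_{ab}\|_2,\|N_{aj}\|_2)^{p-2}$. By Taylor's formula,
\[
\E_j\|N'_{ab}\|_2^p\le\|N_{ab}\|_2^p+2p^2K\rho\|N_{jb}\|_2^2\big(\|N_{ab}\|_2^p+\|N_{aj}\|_2^p\big).
\]
Sum over $a,b$ and average over $j$. Use \eqref{eq:row} for the sum over $j$ in the term with $N_{ab}$, and for the sum over $b$ in the term with $N_{aj}$. The conditional mean of $\Phi'$ is then at most $(1+4rK^3p^2/n)\Phi$. Initially $\Phi\le n^2(\sqrt r\mu)^p$. By Markov's inequality for the stopped process, (i) fails at the stopping time with probability at most
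\begin{equation}\label{eq:p1}
n^2e^{C_1p^2}(\sqrt r/\Lambda)^p .
\end{equation}

\medskip\noindent
{\bf II.} \emph{The norm.} Let $M=\rho N$, so that $M'=M+\rho^{-1}Me_j\tau e_j^*M$. Put $m_s(j)=\tr(|M|^s)_{jj}$. Then $\|(M^s)_{jj}\|\le m_s(j)$, and $m_2(j)\le rK^2\rho$ by \eqref{eq:row}.

Expand $\tr(M')^p$. The words with one factor $\tau$ are centered. There are $\binom pl$ words with $l\ge2$ such factors, and by cyclicity each contributes
\[
\rho^{-l}\tr\prod_{i=1}^l\tau\,(M^{s_i+2})_{jj},\qquad s_i\ge0,\quad\sum_is_i=p-l .
\]
The numbers $m_{s+2}(j)$ are the moments of a positive measure on $[0,\infty)$ of mass $m_2(j)$. By H\"older's inequality,
\[
\prod_im_{s_i+2}(j)\le m_2(j)^{l-1}m_{p-l+2}(j).
\]
Also $\E_j\|\tau\|^l\le K^{l-1}\rho$. So the mean of each word is at most $A^lm_{p-l+2}(j)$, where $A=rK^3$.

Now $\sum_jm_s(j)=\tr|M|^s$, and for $x\ge0$,
\[
\sum_{l=2}^p\binom plA^lx^{p-l+2}\le p^2A^2(x+A)^p\le3p^2A^2\big(x^p+(pA)^p\big).
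\]
Since $p$ is even, it follows that $\Psi=\tr M^p+rn(pA)^p$ grows in conditional mean by a factor of at most $1+3A^2p^2/n$. Initially $\|M\|\le K$, so $\Psi\le2rn(pA)^p$. Hence (ii) fails at the stopping time with probability at most
\begin{equation}\label{eq:p2}
2rn\,e^{C_2p^2}(pA/\Lambda)^p .
\end{equation}

\medskip\noindent
{\bf III.} \emph{The rows.} Nothing changes if $j$ was drawn before. Otherwise $B'=B-e_j\Sigma_je_j^*$. Let $Y=NB'N$, so that $0\le Y\le W$. From $W'=(1+Ne_j\tau e_j^*)Y(1+e_j\tau e_j^*N)$ we get
\begin{equation}\label{eq:W}
W'_{aa}-W_{aa}=N_{aj}\big(\tau Y_{jj}\tau-\Sigma_j\big)N_{ja}+N_{aj}\tau Y_{ja}+Y_{aj}\tau N_{ja}.
\end{equation}
Since $Y_{jj}\le W_{jj}\le Z_j$, the mean of \eqref{eq:W} is negative semidefinite. Thus the stopped $W_{aa}$ is at most $Z_a-1/K$ plus a martingale, whose increments are the centered versions of \eqref{eq:W}.

The diagonal blocks of $Y\ge0$ have norm at most $K$, hence so do all its blocks. The increments therefore have norm at most $C_3\nu$. Using $Y_{ja}=W_{ja}-N_{jj}\Sigma_jN_{ja}$, we also find
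\[
\E_j\|W'_{aa}-W_{aa}\|^2\le C_3\rho\nu^2\big(\|N_{ja}\|_2^2+\|W_{ja}\|_2^2\big).
\]
By (ii), $\|NB\|\le2K^2\Lambda$. Together with \eqref{eq:row} this gives
\[
\rho\sum_j\|W_{ja}\|_2^2=\rho\|NBNe_a\|_2^2\le4rK^6\Lambda^2 .
\]
Averaging over $j$ and summing over the steps, the predictable quadratic variation has norm at most $C_4\nu^2\Lambda^2\le C_4\Lambda^{-2}$.

We apply the matrix Freedman inequality \cite{Tr3}: an $r\times r$ Hermitian martingale started at zero, with increments bounded by $R$ and quadratic variation bounded by $v$, has an eigenvalue reaching $u$ with probability at most $r\exp(-u^2/(2v+2Ru/3))$. With $u=1/K$ and a union bound over $a$, (iii) fails at the stopping time with probability at most
\begin{equation}\label{eq:p3}
rn\exp(-\Lambda^2/C_5).
\end{equation}

Finally, $p^2\ge4\log n$. For large $c$, each of \eqref{eq:p1}, \eqref{eq:p2} and \eqref{eq:p3} is therefore at most $\Lambda^{-p/2}\le n^{-2c}$.
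\end{proof}

\subsection{The dual bound: proof of Theorem \ref{thm:main}}
Let $\beta_j=\mathbf 1\{j\notin U_m\}$ and $V_j=V(t_j)$. The $\beta_j$ are independent of the $t_j$, and $\E\beta_j=1-\kappa$ with $\kappa\le e^{-L}$. We first identify the martingale with a resolvent.

\begin{lemma}\label{lem:T}
In the setting of Proposition \ref{prop:mart}, on $\mathcal E$ there is a feasible $\hat T$ with $N_{\hat T}=N^{(m)}$ whose blocks satisfy
\[
\|\hat T_j-\beta_jt_j\|\le2\nu\beta_j\|t_j\|^2,\qquad
\|V(\hat T_j)-\beta_jV_j\|\le4K^2\nu\|t_j\|^2 .
\]
\end{lemma}

\begin{proof}
Start from $T=0$. At step $k$, with $j=J_k$ and $G=N^{(k-1)}_{jj}$, add the Hermitian matrix $\hat\tau=\tau_k(1+G\tau_k)^{-1}$ to block $j$. Each block is changed at most once. Since $\|G\|\le\nu$ and $\nu$ is small, $\|\hat\tau-\tau_k\|\le2\nu\|\tau_k\|^2$. Consequently $1+\hat\tau\ge1/(2K)$ and $\|G\|\|\hat\tau\|<1$. Moreover $\hat\tau(1-G\hat\tau)^{-1}=\tau_k$. By Lemma \ref{lem:dual} and induction, $T$ stays feasible and $N_T$ follows \eqref{eq:mart}. The last bound comes from $V(s)-V(t)=(1+s)^{-1}(s-t)(1+t)^{-1}$.
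\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eps\le1$. Choose $L$ with $K^2e^{-L}\le\eps/8$, and then $c$ large in terms of $r,K,\eps$. Since $p\le5\sqrt{\log n}$, for large $C$ the hypothesis of (a) implies $\mu\le\Lambda^{-3}$, and the bound in (b) exceeds one unless $\mu\le\Lambda^{-3}$. So we assume $\mu\le\Lambda^{-3}$.

(a). Let $X_\beta=\sum_j\beta_jF_jV_jF_j^*$. By Lemma \ref{lem:T}, on $\mathcal E$,
\begin{equation}\label{eq:Xb}
X_\beta\le1+4K^2\nu\sum_j\|t_j\|^2F_jF_j^* .
\end{equation}
The last sum has independent positive terms of norm at most $K^2$, and its mean is at most $K^2$. It lives on a space of dimension at most $rn$. By the matrix Chernoff bound \cite[Theorem 5.1.1]{Tr4}, its expected norm is at most $K^2(2+\log(rn))$. Off $\mathcal E$ we use $X_\beta\le n$. Thus, for large $c$,
\[
\E(\lmax(X_\beta)-1)_+\le C_6\Lambda^{-2}\log n+3n^{1-2c}\le\eps/8 .
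\]
Given the $t_j$, the mean of $X_\beta$ is $(1-\kappa)X$. By Jensen's inequality, $\E((1-\kappa)\lmax(X)-1)_+\le\eps/8$. As $\kappa\le\eps/8$, part (a) follows.

(b). Note that $1-K\le V_j\le V(K)<1$. Let $s=\lceil1/(4K\nu)\rceil$. For $v=(v_1,\ldots,v_n)$ define the convex function
\[
\phi(v)=\max_{|I|\le s}\lmax\Big(\sum_{j\notin I}F_jv_jF_j^*+V(K)\sum_{j\in I}F_jF_j^*\Big).
\]
Since $\rho=1$, it is $K$-Lipschitz for the norm $\max_j\|v_j\|$.

On $\mathcal E$, replace $\hat T_j$ by $K$ for $j\in I$. This changes $\hat T$ by at most $2K$ in norm, while $\|(N_{\hat T})_{II}\|\le s\nu<1/(2K)$. By Lemma \ref{lem:dual} the result is feasible. Hence $\phi((\beta_jV_j)_j)\le1+4K^5\nu$ on $\mathcal E$. Write $\mathbf V=(V_j)_j$. Jensen's inequality and the Lipschitz bound give, for large $c$,
\[
\E(\phi(\mathbf V)-1)_+\le4K^5\nu+3n^{1-2c}+K^2\kappa\le\eps/4 .
\]
So the set $\mathcal G=\{\phi\le1+\eps/2\}$ has probability at least $1/2$.

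Talagrand's inequality for product measures \cite[Theorem 4.1.1]{Ta} states that $\P(\mathcal G)\,\P(d(\mathbf V,\mathcal G)\ge u)\le e^{-u^2/4}$, where
\[
d(v,\mathcal G)=\sup_{w\ge0,\ \sum w_j^2\le1}\ \inf_{v'\in\mathcal G}\ \sum_{j:\,v_j\ne v'_j}w_j .
\]
Let $x$ be a unit top eigenvector of $X$ and put $w_j=\|F_j^*x\|^2$, so that $\sum_jw_j\le K$. If $I$ indexes the $s$ largest weights, then $\sum_{j\notin I}w_j^2\le K^2/s$. When $d(\mathbf V,\mathcal G)<u$, there is thus $v'\in\mathcal G$ whose disagreements with $\mathbf V$ outside $I$ have total weight at most $uK/\sqrt s$. Since $V_j-v_j'\le K$,
\[
\lmax(X)=\langle x,Xx\rangle\le\phi(v')+uK^2/\sqrt s .
\]
Taking $u=\eps\sqrt s/(2K^2)$ gives $\P(\lmax(X)>1+\eps)\le2\exp(-\eps^2s/(16K^4))$. As $s\ge1/(4K\Lambda\mu)$, this proves (b).
\end{proof}

\subsection{Strong freeness: proof of Theorem \ref{thm:free} and Corollary \ref{cor:dft}}
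Write $\xi_a$ for the variable attached to the column $h_a$, and $i(a)$ for the index of its basis. It is convenient to prove slightly more. We append to each $\xi_a$ an independent uniform point of the unit circle, and keep the names $\xi_a$ and $\nu_i$ for the enlarged variable and its law. For $i\ge1$ let $\A_i=C(\operatorname{supp}\nu_i)$, with state $\nu_i$. Let $(\A,\tau)$ be the reduced free product of $\A_0,\ldots,\A_d$, and write $E=\mathrm{id}\otimes\tau$ on $M_r\otimes\A$.

A \emph{pencil} is a sum $x=\sum_{i=0}^dx_i$ of Hermitian elements $x_i\in M_r\otimes\A_i$, where $x_0$ is given as a Hermitian matrix-valued $*$-polynomial in $\mathbf a$. Its matrix model is
\[
x^{(n)}=x_0(\mathbf A_n)+\sum_ax_{i(a)}(\xi_a)\otimes h_ah_a^* .
\]

\begin{proposition}\label{prop:pencil}
For each pencil $x$ and $\eps>0$ there is $C$ such that, for large $n$,
\[
\P\big(\lmax(x^{(n)})>\lmax(x)+\eps\big)\le2\exp\big(-\mu_n^{-1}e^{-C\sqrt{\log n}}\big).
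\]
\end{proposition}

\begin{proof}
{\bf I.} \emph{The multipliers.} Let $E_i$ be the trace preserving conditional expectation onto the von Neumann algebra generated by $M_r$ and $x_i$. By Voiculescu's subordination theorem \cite{Vo}, for $\operatorname{Im}z>0$ there are $\omega_i(z)\in M_r$ such that
\[
R_i(z):=E_i(z-x)^{-1}=(\omega_i(z)-x_i)^{-1},\qquad0\le i\le d .
\]
Let $g=E(z-x)^{-1}=ER_i$. Applying $E$ to $(z-x)^{-1}(z-x)=1$, and using $E[(z-x)^{-1}x_i]=E[R_ix_i]=g\omega_i-1$, we get
\begin{equation}\label{eq:sub}
\sum_{i=0}^d\omega_i=z+d\,g^{-1}.
\end{equation}
Fix $\theta=\lmax(x)+\eps/2$. Each $R_i$ is analytic near $\theta$, and $R_i(\theta)$ is positive and invertible. So $\omega_i=x_i+R_i^{-1}$ extends analytically to $\theta$, with values in $M_r$. From now on everything is evaluated at $\theta$, and primes denote derivatives in $z$.

We have $R_i\omega_i'R_i=-R_i'=E_i(\theta-x)^{-2}\ge0$, so $\omega_i'\ge0$. With $\Gamma:=(g^{-1})'$, this identity and the derivative of \eqref{eq:sub} give
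\begin{equation}\label{eq:der}
E[R_i\omega_i'R_i]=g\Gamma g,\qquad\sum_{i=1}^d(\Gamma-\omega_i')=\omega_0'-1 .
\end{equation}

\medskip\noindent
{\bf II.} \emph{Verification of Assumption \ref{ass:main}.} Fix a small $\eta>0$. Below, $O(\eta)$ denotes a norm bound, valid for large $n$, whose constant depends only on $x$ and $\eps$.

Condition (B1) extends to matrix coefficients, since it says that $\A_0$ embeds into $\prod M_n/\bigoplus M_n$. So for large $n$ the spectrum of $\omega_0-x_0(\mathbf A_n)$ lies in a fixed compact interval of $(0,\infty)$. Choose a real polynomial within $\eta$ of $1/y$ on that interval, and let $Q>0$ be its value at $\omega_0-x_0(\mathbf A_n)$. Write $\hat h_a=I_r\otimes h_a$ and $g_a=\hat h_a^*Q\hat h_a$. By (B2), $g_a=g+O(\eta)$. For $i=i(a)$ define
\[
F_a=Q^{1/2}\hat h_ag_a^{-1/2},\qquad t_a=g^{-1/2}R_i(\xi_a)g^{-1/2}-1,\qquad Z_a=g^{1/2}\omega_i'g^{1/2}.
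\]
The $F_a$ are isometries and $\|\sum_aF_aF_a^*\|$ is bounded. By (B3), $\|F_a^*F_b\|\le C_\eta\mu_n$ for $a\ne b$. The $t_a$ are centered, and $1+t_a$ is bounded above and away from zero. So (A1) and (A2) hold with $\rho=1$ and $K$ large.

By \eqref{eq:der},
\[
\Sigma_a:=\E[t_aZ_at_a]=g^{1/2}(\Gamma-\omega_i')g^{1/2}=g^{1/2}\Gamma g^{1/2}-Z_a .
\]
Each basis resolves the identity, so \eqref{eq:der} also gives
\[
\sum_bF_b\Sigma_bF_b^*=Q^{1/2}(\omega_0'-1)Q^{1/2}+O(\eta).
\]
Apply (B2) to the polynomial $Q(\omega_0'-1)Q$ and use $ER_0^2\ge g^2$. This yields
\begin{align*}
\sum_{b\ne a}F_a^*F_b\Sigma_bF_b^*F_a
&=g^{-1/2}E[R_0(\omega_0'-1)R_0]g^{-1/2}-\Sigma_a+O(\eta)\\
&\le Z_a-g+O(\eta).
\end{align*}
Since $g>0$ and $\sum_bF_a^*F_bF_b^*F_a$ is bounded, (A3) holds for $\eta$ small and $K$ large.

\medskip\noindent
{\bf III.} \emph{Conclusion.} By Theorem \ref{thm:main}(b), $\sum_aF_aV(t_a)F_a^*\le1+\eta$ outside an event whose probability has the required form. We have
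\[
g^{-1/2}V(t_a)g^{-1/2}=g^{-1}-\omega_i+x_i(\xi_a).
\]
Conjugating the inequality by $Q^{-1/2}$ therefore gives
\[
\sum_{i=1}^d(g^{-1}-\omega_i)+x^{(n)}-x_0(\mathbf A_n)\le\omega_0-x_0(\mathbf A_n)+O(\eta).
\]
By \eqref{eq:sub} this reads $x^{(n)}\le\theta+O(\eta)$. It remains to take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We use Pisier's linearization argument \cite{Pi}. Enumerate the exceptional events of Proposition \ref{prop:pencil} as $\mathcal B_1,\mathcal B_2,\ldots$, for rational $\eps$ and a countable dense family of pencils of all sizes $r$. It suffices to show that for some $l$, and all large $n$, the conclusion of the theorem holds outside $\mathcal B_1\cup\cdots\cup\mathcal B_l$.

Suppose not. Then there are $n_l\to\infty$ and values of the $\xi_a$ which avoid $\mathcal B_1,\ldots,\mathcal B_l$ and violate the conclusion. Let $\mathcal Q$ be a $C^*$-ultraproduct of the $M_{n_l}$. The matrix models define unital $*$-homomorphisms $\pi_i:\A_i\to\mathcal Q$, where for $i=0$ we use (B1). By density,
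\[
\lmax\Big(\sum_i(\mathrm{id}\otimes\pi_i)(x_i)\Big)\le\lmax\Big(\sum_ix_i\Big)
\]
for all $r$ and all Hermitian $x_i\in M_r\otimes\A_i$. So $\sum x_i\mapsto\sum\pi_i(x_i)$ is a well defined unital completely positive map on $\sum_i\A_i$. Represent $\mathcal Q$ faithfully on a Hilbert space and extend the map to $\A$ by Arveson's theorem. Each $\A_i$ lies in the multiplicative domain of the extension. The extension is therefore a $*$-homomorphism $\pi:\A\to\mathcal Q$.

By \cite[Theorem 2]{Dy}, a reduced free product of two $C^*$-algebras with faithful traces is simple and has a unique tracial state, provided one factor contains a unital diffuse abelian subalgebra and the other is not $\C$. Thanks to the appended circle, this applies to $\A$. Hence $\pi$ is isometric, and it pulls the limit of the normalized traces back to $\tau$. This contradicts the choice of the $\xi_a$.

Almost sure convergence follows from the Borel--Cantelli lemma and \eqref{eq:adm}.
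\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dft}]
Apply Theorem \ref{thm:free} with $H_1=I$, $H_2=H$ and Bernoulli laws, so that $\|H'\|=\|Y_1Y_2\|$. The product of two free projections with traces $\delta_1,\delta_2$ has norm $\ell$ (see \cite{VDN}). With high probability, a uniform set of size $\lfloor\delta n\rfloor$ can be placed between Bernoulli sets of densities $\delta\pm\eta$. Since $\|H'\|$ is monotone in both sets, (a) follows.

The upper bound in (b) is Theorem \ref{thm:free} with $\mu_n=n^{-1/2}$. For the lower bound let $n=k^2$. The DFT fixes the indicator of the multiples of $k$. So $\|H'\|=1$ whenever these $k$ rows and $k$ columns are all kept, which has probability $(\delta_1\delta_2)^k$.
\end{proof}

\subsection{Explicit edges: proof of Theorem \ref{thm:frame} and Corollary \ref{cor:BY}}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
Normalizing the $f_j$ changes the eigenvalues of $S$ by a factor $1+o(1)$, so we assume that they are unit vectors. The conditions on $(\alpha,\rho_0)$ are open. By the sandwich argument just used, it is enough to treat Bernoulli sampling.

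\medskip\noindent
{\bf I.} \emph{No outliers.} Put $b_*=((1-\rho_0)(\alpha-\rho_0))^{-1/2}$. Fix $b\ne0$ with
\begin{equation}\label{eq:b}
|b|<b_*,\qquad b\rho_0<1,\qquad-b(1-\rho_0)<1 .
\end{equation}
Take $r=1$, $F_j=f_j$ and $t_j=b(\xi_j-\rho)$. Then (A1) and (A2) hold for large $K$. By (C1), $\rho\sum_j|N_{aj}|^2\to\alpha-\rho_0$ uniformly in $a$. With $Z_j=1$, the left side of (A3) thus tends to $(b/b_*)^2+(\alpha-\rho_0)/K$, and (A3) holds for large $K$.

The variable $V(t_j)$ is affine in $\xi_j$, and $\rho\sum_jf_jf_j^*=\alpha+o(1)$. A direct computation gives
\begin{equation}\label{eq:XS}
1-X=(1+o(1))\,s(b)\,\big(z(b)-S\big)+o(1),
\end{equation}
with deterministic errors, where
\[
z(b)=\frac1b+1+\alpha-2\rho_0+\frac{b}{b_*^2},\qquad
s(b)=\frac{b}{(1+b(1-\rho_0))(1-b\rho_0)} .
\]
The sign of $s(b)$ is that of $b$. By Theorem \ref{thm:main}(a), up to errors tending to zero in probability, $S\le z(b)$ if $b>0$ and $S\ge z(b)$ if $b<0$.

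Note that $z(\pm b_*)=\lambda_\pm$. The hypothesis of (a) is equivalent to $b_*\rho_0<1$, and that of (b) to $b_*(1-\rho_0)<1$. So \eqref{eq:b} allows $b\uparrow b_*$ in case (a) and $b\downarrow-b_*$ in case (b). This gives the upper bound in (a) and the lower bound in (b).

\medskip\noindent
{\bf II.} \emph{The edges are attained.} Take $b<0$ with $|b|$ small. Fix $L$, and let $\hat T$ be as in Lemma \ref{lem:T}. By \eqref{eq:dual} and $(1-N\hat T)^{-1}=1+N_{\hat T}\hat T$,
\[
\tr(1-X(\hat T))^{-1}-D=\tr\big[(1+\hat T)(1+N_{\hat T}\hat T)\big]-n
=\sum_j\beta_jt_j+O\Big(\nu\sum_j|t_j|\Big).
\]
Here $\E(\sum_j\beta_jt_j)^2=O(D)$, $\E\sum_j|t_j|=O(D)$ and $\nu\to0$. So the left side is $o(D)$ in probability.

Since $V(t)\le t$, both $V(\hat T_j)$ and $V_j$ are at most $2|b|\rho$. For small $|b|$, both $X(\hat T)$ and $X$ are therefore at most $1/2$. The resolvent identity then gives
\[
\big|\tr(1-X(\hat T))^{-1}-\tr(1-X)^{-1}\big|\le4\sum_j|V(\hat T_j)-V_j|
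=O\Big(\sum_j(\nu+1-\beta_j)|t_j|\Big).
\]
The last expression has mean $O((\nu+e^{-L})D)$, with a constant independent of $L$. As $L$ is arbitrary, $D^{-1}\tr(1-X)^{-1}\to1$ in probability.

By \eqref{eq:XS}, $D^{-1}\tr(z(b)-S)^{-1}\to s(b)$, and the points $z(b)$ fill a negative half-line. Also $\E\tr S=O(D)$, which gives tightness. Hence the empirical spectral measure of $S$ converges weakly, in probability, to a law with Stieltjes transform $s$.

One checks that $z-1/s=\alpha+\alpha(1-\rho_0)b$. So $b$ is a rational function of $z$ and $s$. On the other hand, $b$ solves a quadratic equation with discriminant $(z-\lambda_+)(z-\lambda_-)$, and $\lambda_-\ne\lambda_+$. Thus $s$ cannot be analytic at $\lambda_+$ or at $\lambda_-$. Both points lie in the support of the limit law, which completes (a) and (b).

\medskip\noindent
{\bf III.} \emph{The Gram matrix.} In case (c), $\gamma_n=D/n$ tends to $\gamma=\rho_0/\alpha\in(0,1)$. The Gram matrix of the whole frame is $P/\gamma_n$ for a projection $P$. Then $(1-P)/(1-\gamma_n)$ is the Gram matrix of a tight frame of unit vectors in $\C^{n-D}$, with coherence $O(\mu_n)$. Its parameter is $\alpha'=\rho_0/(1-\gamma)$, and $\rho_0(1+1/\alpha')<1$ because $\alpha<1$. Let $I$ be the selected set. By (a),
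\[
\lmax((1-P)_{II})\to\big(\sqrt{(1-\gamma)(1-\rho_0)}+\sqrt{\gamma\rho_0}\big)^2=1-\gamma\lambda_- .
\]
This is (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BY}]
(a). Draw $n=\lceil D\log^2D\rceil$ independent copies of $x_1$. The matrix Chernoff bound gives (C1) in probability, and a union bound gives (C2) with probability tending to one. A uniformly chosen $k$-subset of these vectors is an i.i.d. sample. Apply Theorem \ref{thm:frame} with $\rho_0=0$, conditionally on the $n$ vectors.

(b). The vectors are isotropic, and $\E|\langle x_1,x_2\rangle|^{30}=\binom{d+14}{15}^{-l}$. Since $(1+y)^4\le1+15y$ on $[0,1]$,
\[
\binom{d+14}{15}=\prod_{i=1}^{d-1}\Big(1+\frac{15}i\Big)\ge d^4 .
\]
By Markov's inequality, $\P(|\langle x_1,x_2\rangle|>D^{-1/40})\le D^{-13/4}$.

(c). Put $\mu=\sqrt{\log n/D}$, which is admissible. Let $P$ be a fixed projection of rank $D$ and $E$ a diagonal matrix of independent signs. The off-diagonal part of $(HEPEH^*)_{ab}$ is a quadratic form in the signs. Its matrix has Hilbert--Schmidt norm at most $\sqrt D/n$ and operator norm $O(1/n)$. By the Hanson--Wright inequality \cite{RV}, with probability tending to one, for all $a,b$,
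\[
(HEPEH^*)_{ab}=\sum_jH_{aj}P_{jj}\overline{H_{bj}}+O(\mu D/n).
\]
Applied to $P=UU^*$ and $E_1$, this shows that $P_1=HE_1UU^*E_1H^*$ has diagonal entries $(D/n)(1+O(\mu))$. Applied next to $P_1$ and $E_2$, it shows that $HE_2P_1E_2H^*$ has entries $(D/n)(\delta_{ab}+O(\mu))$. So the rows of $\sqrt{n/D}\,HE_2HE_1U$ satisfy (C1) and (C2). Apply Theorem \ref{thm:frame} with $\rho_0=0$ and rescale by $D/k$.
\end{proof}

\end{document}
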